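\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal universal bounds for real roots]{Optimal universal bounds for real roots of random polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_n(x)=\sum_{k=1}^n\xi_kx^{k-1}$, where the coefficients are independent identically distributed real random variables about which nothing else is assumed. We prove that the expected number of negative roots of $f_n$ is at most $\log n+C$, with an absolute constant $C$. Hence, for every symmetric distribution, the expected number of non-zero real roots is at most $2\log n+2C$. Both bounds are attained up to an additive constant. The extremal constant is thus $2$, twice the limiting constant of Logan and Shepp for stable laws. Without symmetry we obtain the bound $3\log n+2C$. We also prove the lower bound $c\log n$, conjectured by Shepp, for every non-degenerate distribution with a finite moment of some positive order, and show that no weaker moment condition suffices.
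\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is the random polynomial
\begin{equation}\label{eq:f}
f_n(x)=\sum_{k=1}^n\xi_kx^{k-1},
\end{equation}
where $\xi_1,\xi_2,\ldots$ are independent identically distributed (i.i.d.)\ copies of a real random variable $\xi$. Let $N_n^+$ and $N_n^-$ be the numbers of its positive and negative roots, counted with multiplicities, and put $N_n=N_n^++N_n^-$. If $f_n$ vanishes identically, all three are set to $0$.

Universality theorems describe the real roots when the coefficients have a scaling limit. Iksanov, Kabluchko and Marynych~\cite{IKM} did this locally for trigonometric polynomials with coefficients attracted to a Gaussian or a stable law, and observed that their method extends to algebraic polynomials. For~\eqref{eq:f} one has $\E N_n\sim\frac2\pi\log n$ for centered laws in the Gaussian domain of attraction~\cite{Kac,EO,IM}. Logan and Shepp~\cite{LS} found $\E N_n\sim c_\alpha\log n$ for symmetric $\alpha$-stable laws, with $c_\alpha\to1$ as $\alpha\downarrow0$. The slowly varying tails studied by Shepp and Farahmand~\cite{SF} give constants in $(0,1)$.

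What remains of universality when there is no scaling limit? A conjecture attributed to Shepp asserted that $\E N_n$ has order $\log n$ for every non-degenerate law. Its upper half was proved, with an unspecified constant, in the work published under the name S\"oze~\cite{Soze2}. Its lower half was disproved by Zaporozhets~\cite{Zap}, who constructed a law with bounded $\E N_n$; see also~\cite{KZ}. This leaves two questions. How many real roots can a random polynomial have? And for which laws is Shepp's prediction correct?

We answer the first question, up to an additive constant, for symmetric laws and for the negative roots of arbitrary laws (Theorems~\ref{theo:upper} and~\ref{theo:sharp}). In particular,
$$
\sup_{\xi\text{ symmetric}}\E N_n=2\log n+O(1).
$$
To our knowledge, no law with a constant larger than $1$ was known. We answer the second question in terms of moments: any power moment suffices, and nothing weaker does (Theorems~\ref{theo:lower} and~\ref{theo:moment}).

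Here is the idea behind the upper bound. As in~\cite{Soze2}, Descartes' rule bounds the number of roots in $(0,1)$ by the number of sign changes of an integrated random walk. We show that replacing the unit time steps of this walk by exponential ones loses only $O(1)$ sign changes on average, whatever the law. For the new walk, the generating function of the probabilities of a sign change is an explicit double integral. Its integrand is concave in a suitable variable, and the tangent line bound can be integrated exactly. The distribution then disappears from the estimate.

Several ingredients come from earlier work. From~\cite{Soze2} we take an anti-concentration inequality for permutations (Lemma~\ref{lem:soze}) and the idea of comparing permutations with uniform order statistics. Evaluating the Kac--Rice formula by Fourier inversion goes back to~\cite{LS}. For integrated stable processes the rate of sign changes was computed in~\cite{PS}. Our examples use the Newton polygon, in the spirit of~\cite{KZ,Soze1}.

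Section~\ref{sec:main} contains the statements. Integrated random walks are studied in Section~\ref{sec:walks}, and the theorems are proved in Section~\ref{sec:zeros}. The Appendix records three standard tools.

We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$. The number of sign changes in a real sequence, after deleting the zeros, is denoted by $V(x_1,\ldots,x_n)$. This function is lower semicontinuous on $\R^n$.

\section{Main results}\label{sec:main}

\subsection{Arbitrary coefficients}

\begin{theorem}\label{theo:upper}
There is an absolute constant $C$ such that for every distribution of $\xi$ and every $n\ge2$,
$$
\E N_n^-\le\log n+C,\qquad \E N_n^+\le2\log n+C.
$$
Consequently, $\E N_n\le3\log n+2C$ in general, $\E N_n\le 2\log n+2C$ if $\xi$ is symmetric, and $\E N_n\le\log n+C$ if $\xi\ge0$.
\end{theorem}

The bound for negative roots and the bound for symmetric laws can be improved only in the value of $C$. Put $h_n=1+\frac12+\cdots+\frac1n$.

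\begin{theorem}\label{theo:sharp}
\begin{itemize}
\item[(i)] For every $n\ge2$ and $\eps>0$ there is a symmetric law for which $\E N_n^+=\E N_n^-\ge h_n-1-\eps$.
\item[(ii)] There is a symmetric law, not depending on $n$, for which
$$
\limsup_{n\to\infty}\frac{\E N_n}{\log n}=2.
$$
\end{itemize}
\end{theorem}

\begin{remark}
We do not determine the optimal constant for all real roots of non-symmetric laws. The two theorems place it in $[2,3]$. It would equal $2$ if Lemma~\ref{lem:gen} held without symmetry, which is not used anywhere else in the proof of the upper bound.
\end{remark}

\subsection{Coefficients with a finite moment}

\begin{theorem}\label{theo:lower}
Suppose that $\xi$ is not a.s.\ constant and $\E|\xi|^\eps<\infty$ for some $\eps>0$. Then there is $c>0$ such that $\E N_n^-\ge c\log n$ for all large $n$. Hence $\E N_n$ has exact order $\log n$.
\end{theorem}

No symmetry, centering or regular variation is assumed here. The moment condition is optimal in the following sense.

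\begin{theorem}\label{theo:moment}
Let $w:[0,\infty)\to[0,\infty)$ be non-decreasing, with $w(x)=O(x^\eps)$ as $x\to\infty$ for every $\eps>0$. There is a symmetric law with a density such that $\E w(|\xi|)<\infty$ and $\E N_n=o(\log n)$.
\end{theorem}

\section{Sign changes of integrated random walks}\label{sec:walks}

Throughout this section $E_0,E_1,\ldots$ are standard exponential variables, independent of each other and of the steps of the walks.

\subsection{Exponential time steps}
Let $\eta_1,\eta_2,\ldots$ be i.i.d., and put
$$
S_k=\eta_1+\cdots+\eta_k,\qquad J_k=E_1S_1+\cdots+E_kS_k.
$$

\begin{proposition}\label{prop:exp}
For every law of $\eta_1$ we have $\E V(J_1,\ldots,J_n)\le\log n$. If the law is symmetric, then $\E V(J_1,\ldots,J_n)\le\frac12\log n+1$.
\end{proposition}

By lower semicontinuity and Fatou's lemma, we may assume in this subsection that $\eta_1$ is bounded and has a density. Let $U_1,U_2,\ldots$ be uniform on $[0,1]$, independent of each other and of everything else. Put $A_k=\sum_{j\le k}\eta_jU_j$. For $k\ge2$ the conditional density $p_k$ of $A_k$ given $\eta_1,\ldots,\eta_k$ is continuous and bounded by $1/\max_{j\le k}|\eta_j|$. Define
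$$
R_k=\E\big[|S_k|\,p_k(0)\big].
$$
Let $\delta_\eps$ be the centered normal density with variance $\eps^2$. Since $|S_k|p_k\le k$, dominated convergence gives $\E[|S_k|\delta_\eps(A_k)]\to R_k$ as $\eps\downarrow0$.

\begin{lemma}\label{lem:R}
For $k\ge2$ we have $\P[J_{k-1}J_k<0]=R_k/k$ and $R_k\le1$.
\end{lemma}
\begin{proof}
Let $\Gamma=E_0+\cdots+E_k$. The ratios $(E_j+\cdots+E_k)/\Gamma$, $1\le j\le k$, are uniform order statistics independent of $\Gamma$. As $J_k=\sum_j\eta_j(E_j+\cdots+E_k)$ and the $\eta_j$ are exchangeable, $(S_k,J_k)$ has the law of $(S_k,\Gamma A_k)$. Therefore
$$
\E[|S_k|\delta_\eps(J_k)]\to\E[\Gamma^{-1}]\,R_k=R_k/k.
$$
On the other hand, integrating first over $E_k$ gives
$$
\int_0^\infty|S_k|\,\delta_\eps(J_{k-1}+sS_k)e^{-s}\dd s.
$$
This is at most $1$ and converges a.s.\ to $e^{-s_*}\mathbf 1_{\{s_*>0\}}$, where $s_*=-J_{k-1}/S_k$. The limit is the conditional probability of $0<s_*<E_k$, that is, of $J_{k-1}J_k<0$.

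The density $p_k$ is log-concave and symmetric about $S_k/2$. It is therefore at least $p_k(0)$ between $0$ and $S_k$, whence $|S_k|p_k(0)\le1$.
\end{proof}

The next inequality is the source of the optimal constant.

\begin{lemma}\label{lem:gen}
If $\eta_1$ is symmetric, then for $0<z<1$,
$$
\sum_{k\ge2}\frac{R_k}{k}z^k\le\frac12\log\frac1{1-z}.
$$
\end{lemma}
\begin{proof}
Put $B_k=S_k-A_k$ and $R_k(\eps)=\E[|B_k|\delta_\eps(A_k)]$ for $k\ge1$. The variable $|A_k|\delta_\eps(A_k)$ is bounded and tends to $0$ a.s., so $R_k(\eps)\to R_k$ for $k\ge2$. By Fatou's lemma it suffices to bound the lower limit of $G_\eps=\sum_{k\ge1}R_k(\eps)z^k/k$.

\vspace*{2mm}\noindent\emph{An exact formula.}
Let $\varphi$ be the characteristic function of $\eta_1$, which is real and even. Let $\bar\varphi(x,y)$ be its average over the segment between $x$ and $y$. Then $\E e^{{\rm i}(xA_k+yB_k)}=\bar\varphi(x,y)^k$. Put $\chi(x)=e^{-x^2/2}$. From
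$$
\delta_\eps(a)=\frac1\pi\int_0^\infty\chi(\eps x)\cos(xa)\dd x,\qquad
|b|=\frac2\pi\int_0^\infty\frac{1-\cos(yb)}{y^2}\dd y
$$
we obtain
$$
R_k(\eps)=\frac1{\pi^2}\int_0^\infty\!\!\int_0^\infty\chi(\eps x)\,
\frac{2\bar\varphi(x,0)^k-\bar\varphi(x,y)^k-\bar\varphi(x,-y)^k}{y^2}\dd y\dd x.
$$
The numerator is at most $\min(4,y^2\E B_k^2)$ in absolute value, so we may sum over $k$ under the integral. The function
$$
\Psi(x)=\int_0^x(1-z\varphi(v))\dd v
$$
is odd and strictly increasing, and $1-z\bar\varphi(x,y)=(\Psi(x)-\Psi(y))/(x-y)$. Put $u(x)=\log\frac{\Psi(x)}{(1-z)x}$. Summing and substituting $y=rx$ yields
\begin{equation}\label{eq:exact}
G_\eps=\frac1{\pi^2}\int_0^\infty\!\!\int_0^\infty\chi(\eps x)
\log\frac{1-r^2e^{2(u(rx)-u(x))}}{1-r^2}\,\frac{{\rm d}r}{r^2}\,\frac{{\rm d}x}{x}.
\end{equation}

\vspace*{2mm}\noindent\emph{Concavity.}
Both for $r<1$ and for $r>1$, the function $s\mapsto\log\frac{1-r^2e^{2s}}{1-r^2}$ is concave on its domain, which is a half-line containing $0$. It lies below its tangent at $0$, namely $-2r^2s/(1-r^2)$.

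The function $u$ is bounded, $u(0+)=0$, and $|xu'(x)|=O(\min(1,x^2))$. Thus $|u(x)-u(rx)|=O(|\log r|\min(1,(1+r)^2x^2))$, which justifies the use of Fubini's theorem in
$$
G_\eps\le\frac1{\pi^2}\int_0^\infty\frac{2F_\eps(r)}{1-r^2}\dd r,\qquad
F_\eps(r)=\int_0^\infty\chi(\eps x)\big(u(x)-u(rx)\big)\frac{{\rm d}x}x.
$$
A change of variables gives
$$
F_\eps(r)=\int_0^\infty u(x/\eps)\big(\chi(x)-\chi(x/r)\big)\frac{{\rm d}x}x.
$$
The difference $\chi(x)-\chi(x/r)$ has constant sign, and its integral against ${\rm d}x/x$ is $\log(1/r)$. Also $u(\infty)=-\log(1-z)$, since $\varphi$ vanishes at infinity. Hence $|F_\eps(r)|\le\|u\|_\infty|\log r|$ and $F_\eps(r)\to u(\infty)\log(1/r)$. The lemma follows by dominated convergence, because
$$
\int_0^\infty\frac{2\log(1/r)}{1-r^2}\dd r=\frac{\pi^2}2.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Let $n\ge2$. By Lemma~\ref{lem:R}, the expectation equals $\sum_{k=2}^nR_k/k\le\log n$. In the symmetric case apply Lemma~\ref{lem:gen} with $z=1-1/n$, and note that $R_k(1-z^k)/k\le1/n$.
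\end{proof}

\subsection{Unit time steps}
Fix $\theta\in\{1,-1\}$. From now on,
$$
S_k=\sum_{j=1}^k\theta^{j-1}\xi_j,\qquad I_k=S_1+\cdots+S_k=\sum_{j=1}^k(k-j+1)\theta^{j-1}\xi_j.
$$

\begin{proposition}\label{prop:unit}
For every law of $\xi$, the expectation $\E V(I_1,\ldots,I_n)$ is at most $\log n+C$ if $\theta=1$, and at most $\frac12\log n+C$ if $\theta=-1$. The constant $C$ is absolute.
\end{proposition}

Again we may assume that $\xi$ has a density. We compare $I_k$ with
$$
J_k=\sum_{j\le k}E_jS_j\quad(\theta=1),\qquad
J_k=2\sum_{j\le k/2}E_jS_{2j}\quad(\theta=-1,\ k\text{ even}).
$$
For $\theta=-1$, the walk $(S_{2j})$ has the symmetric steps $\xi_{2j-1}-\xi_{2j}$. Thus Proposition~\ref{prop:exp} gives the desired bounds for $J$ in both cases.

For fixed $k\ge8$, let $\cA_k$ be the $\sigma$-field generated by the unordered set $\{\xi_1,\ldots,\xi_k\}$, and put
$$
\bar\xi=\frac1k\sum_{j\le k}\xi_j,\qquad\sigma^2=\sum_{j\le k}(\xi_j-\bar\xi)^2,\qquad\varrho=\frac{|\bar\xi|}\sigma.
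$$
If $\theta=1$, let $\cB_k=\cA_k$. If $\theta=-1$, let $\cB_k$ be generated by the two unordered sets of the $\xi_j$, $j\le k$, with odd and with even indices. In both cases $S_k$ is $\cB_k$-measurable. For $\theta=-1$ we also use
$$
D=\sum_{j\le k}(-1)^{j-1}(\xi_j-\bar\xi),\qquad d=|D|/\sigma,\qquad\Omega_k=\{d^2\le k/4\}.
$$
Then $S_k=D+\bar\xi\,\mathbf 1_{\{k\text{ odd}\}}$. By Lemma~\ref{lem:hoeffding}, $\E[d^4|\cA_k]\lesssim1$, and so $\P[\Omega_k^c]\lesssim k^{-2}$. Finally, let
$$
C_k=\{I_{k-1}I_k<0\}\subset\{|I_k|\le|S_k|\}.
$$

\begin{lemma}\label{lem:small}
If $\theta=1$ and $1\le\Lambda\le k/8$, then
$$
\P\big[|I_k|\le\Lambda(\sigma+|S_k|)\,\big|\,\cB_k\big]\lesssim\Lambda/k.
$$
If $\theta=-1$ and $\Lambda\ge1$, then on $\Omega_k$,
$$
\P\big[|I_k|\le\Lambda\sigma\,\big|\,\cB_k\big]\lesssim\frac\Lambda k,\qquad
\P[C_k|\cB_k]\lesssim\frac{(1+d)^2}{k(1+\varrho)}.
$$
\end{lemma}
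\begin{proof}
Given $\cB_k$, the coefficients form one or two classes, which are permuted uniformly and independently. The weights $k-j+1$ form an arithmetic progression on each class. For each class take the sum of squared deviations from its own mean, and let $\tau^2$ be the largest of these sums. Put $m=\E[I_k|\cB_k]$.

Then $I_k=m+c\tau Z+Z'$, where $c\in\{\pm1,\pm2\}$ and $Z$ is a statistic as in Lemma~\ref{lem:soze}. The variable $Z'$ is conditionally independent of $Z$, with conditional second moment $\lesssim k^2\tau^2$. Let $\lambda>0$ be $\cB_k$-measurable. Cover $[-\lambda,\lambda]$ by intervals of length $\tau$, apply Lemma~\ref{lem:soze} given $Z'$, and then apply Chebyshev's inequality to $Z'$. This gives
\begin{equation}\label{eq:small}
\P[|I_k|\le\lambda\,|\,\cB_k]\lesssim\frac{1+\lambda/\tau}k\Big(1+\frac{(|m|-\lambda)^+}{k\tau}\Big)^{-2}.
\end{equation}

If $\theta=1$, then $\tau=\sigma$ and $m=(k+1)S_k/2$, and the first claim follows.

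If $\theta=-1$, the decomposition of $\sigma^2$ into the two classes gives $\tau^2\le\sigma^2\le2\tau^2+2D^2/k$. Thus $\sigma/2\le\tau\le\sigma$ on $\Omega_k$, and the second claim follows. Moreover, $m=\lceil k/2\rceil\bar\xi+O(k|D|)$ and $|S_k|\le(d+\varrho)\sigma$. With $\lambda=|S_k|$, the right-hand side of~\eqref{eq:small} is therefore
$$
\lesssim k^{-1}(1+d+\varrho)\big(1+(\varrho/4-C'd)^+\big)^{-2}
$$
for an absolute $C'\ge1$. Distinguishing the cases $\varrho\ge8C'd$ and $\varrho<8C'd$ gives the last claim.
\end{proof}

Let $\mu$ be a median of $\xi$, and let $\Phi$, $a_r$, $b_r$ be as in Lemma~\ref{lem:scales}. When $\theta=-1$, the median dominates the fluctuations up to a certain time $\kappa$, which we now define. If $\theta=1$ or $\mu=0$, put $\kappa=2$. Otherwise let $\kappa$ be the least even integer not smaller than $1/\Phi(|\mu|)$. Since $a^2\Phi(a)$ is non-decreasing,
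\begin{equation}\label{eq:kappa}
a_r\ge|\mu|\sqrt{r/\kappa}\qquad\text{for }r\ge\kappa,\ \theta=-1.
\end{equation}

\begin{lemma}\label{lem:initial}
We have $\sum_{2\le k\le\kappa}\P[C_k]\lesssim1$.
\end{lemma}
\begin{proof}
We may assume $\kappa\ge8$, so that $\theta=-1$ and $\Phi(|\mu|)\le2/\kappa$. Let $8\le k\le\kappa$, $T=k/\kappa$ and $\delta=T^{1/4}/2$. Then
$$
\P\Big[\sum_{j\le k}(\xi_j-\mu)^2>\delta^2\mu^2\Big]\le k\Phi(\delta|\mu|)\le\frac{k\Phi(|\mu|)}{\delta^2}\lesssim T^{1/2}.
$$
Outside this event $\sigma\le\delta|\mu|$ and $|\bar\xi|\ge|\mu|/2$, so $\varrho\ge T^{-1/4}$. Lemma~\ref{lem:small} now gives
$$
\P[C_k]\lesssim k^{-2}+k^{-1}\E(1+\varrho)^{-1}\lesssim k^{-2}+k^{-1}(k/\kappa)^{1/4},
$$
and we sum over $k$.
\end{proof}

\begin{lemma}\label{lem:mismatch}
For even $k\ge\kappa$ we have $\P[I_kJ_k<0]\lesssim(\kappa/k)^{1/4}$.
\end{lemma}
\begin{proof}
We may assume $k$ is large. The event in question implies $|I_k|\le|I_k-J_k|$.

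\vspace*{2mm}\noindent{\sc Case $\theta=1$.}
By Lemma~\ref{lem:hoeffding},
$$
\E[(I_k-J_k)^2|\cA_k]=\sum_{j\le k}\E[S_j^2|\cA_k]\lesssim k(\sigma+|S_k|)^2.
$$
Compare both $|I_k|$ and $|I_k-J_k|$ with $k^{3/4}(\sigma+|S_k|)$, using Lemma~\ref{lem:small} and Chebyshev's inequality.

\vspace*{2mm}\noindent{\sc Case $\theta=-1$.}
Put $T=k/\kappa$. We first show that
\begin{equation}\label{eq:rho}
\P[\varrho>3T^{-1/4}]\lesssim T^{-1/4}.
\end{equation}
With probability $1-O(1/k)$, at least $k/4$ of the coefficients lie on each side of $\mu$. In that case $|\bar\xi-\mu|\le2\sigma/\sqrt k$. Next take $r=\kappa T^{1/2}$. Since $\E[S_k^2|\cA_k]\lesssim\sigma^2$, on $\{\sigma\le a_r\}$ we have $|S_k|\lesssim a_r$ with conditional probability at least $1/2$. Lemma~\ref{lem:scales}(ii) thus gives $\P[\sigma\le a_r]\lesssim T^{-1/4}$. On the complement, $|\mu|\le T^{-1/4}\sigma$ by~\eqref{eq:kappa}. This proves~\eqref{eq:rho}.

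Since $S_{2j-1}=S_{2j}+\xi_{2j}$, we have
$$
I_k-J_k=\frac{k\bar\xi}2-\frac D2+2\sum_{j\le k/2}(1-E_j)S_{2j}.
$$
By Lemma~\ref{lem:hoeffding}, the sum of the last two terms has second moment $\lesssim k\sigma^2$ given $\cA_k$. Put $\lambda=3kT^{-1/4}\sigma$. On $\{\varrho\le3T^{-1/4}\}$ we obtain $\P[|I_k-J_k|>\lambda\,|\,\cA_k]\lesssim k^{-1/2}$. Finally, $\P[|I_k|\le\lambda]\lesssim T^{-1/4}+k^{-2}$ by Lemma~\ref{lem:small}.
\end{proof}

For $t\in\{1,2,4,\ldots\}$ let $\mathcal R_t$ be the set of integers in $(\kappa t^8,\kappa(2t)^8]$, and put $\ell=\kappa t^7$. For $k\in\mathcal R_t$ let $B_k$ be the event that $S_kS_{k+i}<0$ for some $i\le\ell$.

\begin{lemma}\label{lem:double}
We have $\sum_{k\in\mathcal R_t}\P[C_k\cap B_k]\lesssim t^{-1/8}$.
\end{lemma}
\begin{proof}
We may assume $t\ge2$. The event $B_k$ is determined by $S_k$ and by later coefficients, so it is independent of $C_k$ given $\cB_k$. By Lemma~\ref{lem:small} and the Cauchy--Schwarz inequality,
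$$
\P[C_k\cap B_k]\lesssim k^{-2}+k^{-1}\P[B_k]^{1/2}.
$$
It therefore suffices to show that the average of $\P[B_k]$ over $\mathcal R_t$ is $\lesssim t^{-1/4}$.

Take $r=\kappa t^{15/2}$ and write $a=a_r$, $b=b_r$. By Lemma~\ref{lem:scales}(i), outside an event of probability $2\ell/r=2t^{-1/2}$,
$$
\max_{i\le\ell}|S_{k+i}-S_k|\le
\begin{cases}a+|b|,&\theta=-1,\\ a+\ell|b|,&\theta=1.\end{cases}
$$
If $\theta=-1$, then $|b|\le2a$ by~\eqref{eq:kappa}. In this case, and also if $\theta=1$ and $\ell|b|\le a$, it remains to note that $\P[|S_k|\le3a]\lesssim\sqrt{r/k}\le t^{-1/4}$ by Lemma~\ref{lem:scales}(ii).

Suppose that $\theta=1$ and $\ell|b|>a$. We must bound the average of $\P[|S_k|\le2\ell|b|]$. Cover $\mathcal R_t$ by consecutive windows of length $h=\lceil\kappa t^{29/4}\rceil$. With probability at least $1-2h/r$, the walk stays within distance $a$ of a line of slope $b$ throughout a given window. It then visits $[-2\ell|b|,2\ell|b|]$ at most $6\ell+1$ times in that window. The average is therefore $\lesssim\ell/h+h/r\lesssim t^{-1/4}$.
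\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unit}]
Lemma~\ref{lem:initial} accounts for the indices $k\le\kappa$. Cut each $\mathcal R_t$ into $255t$ blocks $(k',k'']$ of length $\ell$, and keep those with $k'<n$. Their endpoints are even and at most $2n$.

On $C_k$ the signs of $S_k$ and $I_k$ agree. Hence, if $C_k$ occurs and is followed by another sign change of $I$ in the same block, then $B_k$ occurs. It follows that
$$
\sum_{k'<k\le k''}\mathbf 1_{C_k}\le\mathbf 1_{\{I_{k'}I_{k''}<0\}}+2\sum_{k'<k\le k''}\mathbf 1_{C_k\cap B_k}.
$$
By Lemma~\ref{lem:double}, the last terms contribute $\lesssim\sum_tt^{-1/8}\lesssim1$ to the expectation. By Lemma~\ref{lem:mismatch}, replacing $I$ by $J$ at all endpoints costs $\lesssim\sum_tt\cdot t^{-2}\lesssim1$. What remains is at most the number of sign changes of $J$ up to time $2n$, which is bounded by Proposition~\ref{prop:exp}.
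\end{proof}

\section{Counting the real roots}\label{sec:zeros}

\subsection{Proof of Theorem~\ref{theo:upper}}
Suppose $f_n\not\equiv0$ and expand $f_n(\theta x)/(1-x)^2$ in powers of $x$. The first $n$ coefficients are $I_1,\ldots,I_n$, and from $I_n$ onwards they form an arithmetic progression. The whole sequence thus has at most $V(I_1,\ldots,I_n)+1$ sign changes.

By Descartes' rule for power series~\cite[Part~V]{PolSz}, this number bounds the zeros of the quotient in $(0,1)$, with multiplicities. If the quotient is a polynomial, it bounds all its positive zeros. In either case $f_n(\theta x)$ has at most $V(I_1,\ldots,I_n)+3$ zeros in $(0,1]$.

The polynomial $x^{n-1}f_n(1/x)$ has the same law as $f_n$, so the expected numbers of zeros in $(0,1]$ and $[1,\infty)$ agree. Proposition~\ref{prop:unit} gives the two displayed bounds. For symmetric $\xi$ the variables $N_n^+$ and $N_n^-$ have the same law, and for $\xi\ge0$ we have $N_n^+=0$. \qed

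\subsection{Proof of Theorem~\ref{theo:sharp}}
Let $\nu_{\Lambda,A}$ be the law of $\pm Ae^{-Y}$, where $Y=e^{\Lambda U}$, the variable $U$ is uniform on $[0,1]$, and the sign is fair and independent of $U$. Fix $n$ and a set $\mathcal K\subset\{1,\ldots,n\}$ of size $m\ge1$. Suppose that the $\xi_k$, $k\in\mathcal K$, are i.i.d.\ with law $\nu_{\Lambda,A}$, and that the other coefficients are fixed and bounded by $M$. We claim that
\begin{equation}\label{eq:records}
\E N_n^\pm\ge h_m-1-\eps
\end{equation}
if $\Lambda$ is large in terms of $n,\eps$, and $A$ is large in terms of $n,\Lambda,M$.

As $\Lambda\to\infty$, with probability tending to $1$ all $Y_k$ exceed $\log(2n)$ and any two of them differ by a factor of at least $2n+2$. Call $k\in\mathcal K$ a left record if $Y_k<Y_j$ for all $j<k$ in $\mathcal K$. For such $k$ consider $|x|=e^{-2Y_k}$. For any other $j\in\mathcal K$,
$$
\log\frac{|\xi_jx^{j-1}|}{|\xi_kx^{k-1}|}=Y_k-Y_j-2(j-k)Y_k\le-Y_k.
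$$
For large $A$ the terms outside $\mathcal K$ are negligible, so the $k$th term determines the sign of $f_n(x)$. The same holds for right records, defined symmetrically, at $|x|=e^{2Y_k}$.

These test values of $|x|$ increase with $k$. The expected number of indices that are left or right records is $2h_m-1$. On either half-line, two consecutive such indices give opposite signs with conditional probability $1/2$. This proves~\eqref{eq:records}, and (i) is the case $m=n$.

For (ii), put $n_0=2$, $p_j=n_{j-1}^{-3}$ and $n_j=p_j^{-j}$. Let $\xi$ have law $\nu_{\Lambda_j,A_j}$ with probability $p_j$, in which case we say it has type $j$. Let it be $\pm1$ with the remaining probability. Choose $\Lambda_j,A_j$ inductively so that~\eqref{eq:records} holds with $n=n_j$, $\eps=1$, $M=\max(1,A_1,\ldots,A_{j-1})$ and every $\mathcal K$.

With probability tending to $1$, none of the first $n_j$ coefficients has type larger than $j$, and at least $n_j^{1-1/j}/2$ of them have type $j$. Conditioning on the types gives $\E N_{n_j}\ge(2-o(1))\log n_j$. The reverse inequality is Theorem~\ref{theo:upper}. \qed

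\subsection{Proof of Theorem~\ref{theo:lower}}
We may assume $\eps\le2$. Then $\Phi(a)=O(a^{-\eps})$, so $a_r=O(r^{1/\eps})$. Also $a_r\to\infty$, so $|b_r|\le2a_r$ for large $r$. By Lemma~\ref{lem:scales}(i), for large $r$ and $1\ge w_1\ge\cdots\ge w_k\ge0$,
\begin{equation}\label{eq:alt}
\P\Big[\Big|\sum_{j\le k}(-1)^jw_j\xi_j\Big|>3a_r\Big]\le\frac{2k}r.
\end{equation}

\vspace*{2mm}\noindent\emph{Regular scales.}
Put $A=4/\eps$ and $\beta_i=\log_2a_{2^i}$ for $i\ge i_0$. Call $i$ regular if $\beta_{i+j}\le\beta_i+Aj$ for all $j\ge1$. Working from left to right, cover the irregular $i\le I$ by disjoint intervals $[i,i+j)$ across which $\beta$ increases by more than $Aj$. As $\beta$ is non-decreasing, their total length $T$ satisfies
$$
AT\le\beta_{I+T}-\beta_{i_0}\le(I+T)/\eps+O(1).
$$
So $T\le I/3+O(1)$, and for large $I$ at least half of the $i\le I$ are regular. For regular $i$ and $m=2^i$ we have $a_{sm}\le(2s)^Aa_m$ for all $s\ge1$.

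\vspace*{2mm}\noindent\emph{A root at each regular scale.}
Let $L$ be a large even integer, and let $K$ be a large integer depending on $L$ and $A$. For a large regular $m=2^i$ put
$$
\nu=KLm,\qquad m'=L\nu,\qquad x_1=e^{-1/(Lm)},\qquad x_2=e^{-1/(Lm')},
$$
and suppose that $n\ge\nu+Lm'$. Write $f_n(-x)=g_1(x)+g_2(x)$, where $g_1$ consists of the first $\nu$ terms.

By Lemma~\ref{lem:scales}(ii), $\P[|g_1(x_1)|\le a_m]\lesssim L^{-1/2}$. Split $g_2(x_1)$ into blocks of $Lm$ terms, numbered by $s\ge K$, so that the weights in block $s$ are at most $e^{-s}$. By~\eqref{eq:alt} with $r=s^2Lm$, block $s$ exceeds $3e^{-s}(2s^2L)^Aa_m$ in absolute value with probability at most $2/s^2$. For large $K$ these thresholds add up to less than $a_m$. Hence $f_n(-x_1)$ has the sign of $g_1(x_1)$ with probability $1-O(L^{-1/2}+K^{-1})$.

Put $a'=a_{m'}$ and $G=x_2^{-\nu}g_2(x_2)$, and note that $x_2^\nu\ge1/2$. By~\eqref{eq:alt} and Lemma~\ref{lem:scales}(ii),
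$$
\P[|g_1(x_2)|>3a']\le2/L,\qquad\P[|G|\le6a']\lesssim L^{-1/2}.
$$
Hence $f_n(-x_2)$ has the sign of $G$ with probability $1-O(L^{-1/2})$.

Write $G=\xi_{\nu+1}-x_2G_1$. Then $G'=G_1+(-x_2)^{n-\nu-1}\xi_{n+1}$ has the same law as $G$. If $|G|>6a'$ and $|\xi_{\nu+1}|,|\xi_{n+1}|\le2a'$, then $GG'<0$. Since $\P[|\xi|>2a']\le1/m'$, the variable $G$ takes each sign with probability at least $1/3$ when $L$ is large.

Now $G$ is independent of $g_1(x_1)$. Therefore $f_n$ has a root in $(-x_2,-x_1)$ with probability at least $1/4$. This applies to a positive proportion of the $i\le\log_2n$, and each point lies in a bounded number of these intervals. \qed

\subsection{Proof of Theorem~\ref{theo:moment}}
Let $\zeta_1,\zeta_2,\ldots$ be independent and uniform on $[-2,-1]\cup[1,2]$.

\begin{lemma}\label{lem:polygon}
Fix real numbers $y_1,\ldots,y_n$, and let $d_k\ge0$ be the vertical distance from $(k,y_k)$ to the least concave majorant of these points. The expected number of positive roots of $\sum_k\zeta_ke^{y_k}x^{k-1}$ is at most $2\sum_ke^{-d_k}$.
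\end{lemma}
\begin{proof}
The roots are a.s.\ simple. Put $x=e^t$ and
$$
w_k(t)=\exp\big(y_k+tk-\max_j(y_j+tj)\big).
$$
The line splits into finitely many intervals, on each of which one index $j$ attains the maximum. A.s.\ no endpoint is a root. On such an interval the equation reads $-\sum_{k\ne j}\zeta_kw_k(t)=\zeta_j$.

The density of $\zeta_j$ is at most $1/2$. So the expected number of solutions is at most half the expected total variation of the left-hand side. Summing over the intervals bounds the expected number of roots by the sum of the total variations of the $w_k$ on $\R$. Each $w_k$ is log-concave with supremum $e^{-d_k}$, so its variation is at most $2e^{-d_k}$.
\end{proof}

Choose a non-increasing function $\epsilon(y)\to0$ with $w(2e^y)=O(e^{y\epsilon(y)})$. Choose integers $M_j\to\infty$ with
$$
M_0=2,\qquad M_j\le M_{j+1}\le M_j+1,\qquad M_j^2\epsilon(j)\to0.
$$
Define $q_0=1$, $q_{j+1}=q_j/M_j$, $v_0=0$ and $v_{j+1}=v_j+M_j^2$. Let $L_1,L_2,\ldots$ be i.i.d.\ levels with $\P[L_k\ge j]=q_j$, independent of the $\zeta_k$, and put $\xi_k=\zeta_ke^{v_{L_k}}$. Since $j\le v_j\le jM_j^2$, we have $w(2e^{v_j})\le e^{o(j)}$. As $q_j\le2^{-j}$, it follows that $\E w(|\xi|)<\infty$.

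Let $J$ be the largest $j$ with $q_j\ge1/n$. Then $J=o(\log n)$, because $M_j\to\infty$. By Lemma~\ref{lem:polygon} and symmetry, it suffices to prove that
$$
\sum_{2\le k\le(n+1)/2}\E e^{-d_k}\lesssim J+1.
$$
Let $i(k)$ be the largest $i$ such that both $[1,k/2]$ and $(k,n]$ contain an index of level at least $i$. It is independent of $L_k$, and $\P[i(k)<j]\le2e^{-q_jk/3}$. Consequently,
\begin{equation}\label{eq:levels}
\sum_j\sum_kq_j\,\P[i(k)<j]\lesssim\sum_j\min(1,nq_j)\lesssim J+1.
\end{equation}

\vspace*{2mm}\noindent{\sc Case $L_k>i(k)$.}
Use $e^{-d_k}\le1$ and~\eqref{eq:levels}.

\vspace*{2mm}\noindent{\sc Case $L_k=j<i(k)=i$.}
Here $d_k\ge v_i-v_j$, and
$$
\sum_{j<i}q_je^{v_j-v_i}\lesssim q_iM_{i-1}e^{-M_{i-1}^2}\lesssim q_{i+1}.
$$
So~\eqref{eq:levels} applies again.

\vspace*{2mm}\noindent{\sc Case $L_k=i(k)=j$.}
Let $k+G$ be the first index after $k$ of level larger than $j$. The variable $G$ is geometric with mean $1/q_{j+1}$. The events $k+G>n$ contribute at most
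$$
\sum_jnq_je^{-nq_{j+1}/3}\lesssim M_J\le J+2.
$$
Otherwise, consider the chord from an index in $[1,k/2]$ of level at least $j$ to the index $k+G$. It shows that $d_k\ge M_j^2k/(k+2G)$, whence
$$
e^{-d_k}\le e^{-M_j^2/2}+e^{-M_j^2k/(4G)}.
$$
The first term is covered by~\eqref{eq:levels}, since $q_je^{-M_j^2/2}\le q_{j+1}$. The expectation of the second, summed over $k$, is at most $\min(n,4\E G/M_j^2)\le\min(n,4/q_j)$. Multiplying by $q_j$ and summing over $j$ gives $\lesssim J+1$. \qed

\section{Appendix}

Let $\xi$ be non-degenerate with median $\mu$, and put
$$
\Phi(a)=\E\min\{1,(\xi-\mu)^2/a^2\}.
$$
This function is continuous, non-increasing and tends to $0$ at infinity, while $a^2\Phi(a)$ is non-decreasing. For $r>1/\Phi(0+)$ let $a_r$ be the largest solution of $\Phi(a)=1/r$. If $\xi$ has a density, this covers all $r>1$. Put
$$
b_r=\mu+\E\big[(\xi-\mu)\mathbf 1_{\{|\xi-\mu|\le a_r\}}\big],
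$$
so that $|b_r|\le|\mu|+a_r$.

\begin{lemma}\label{lem:scales}
Let $w_1,\ldots,w_k$ be real numbers.
\begin{itemize}
\item[(i)] If all $|w_j|\le1$, then $\P[\max_{i\le k}|\sum_{j\le i}w_j(\xi_j-b_r)|>a_r]\le2k/r$.
\item[(ii)] If all $|w_j|\ge1/3$ and $\lambda\ge1$, then
$$
\sup_x\P\Big[\Big|\sum_{j\le k}w_j\xi_j-x\Big|\le\lambda a_r\Big]\lesssim\lambda\sqrt{r/k}.
$$
The bound persists if an independent variable is added to the sum.
\end{itemize}
\end{lemma}
\begin{proof}
With probability at least $1-k/r$, all $|\xi_j-\mu|$ are at most $a_r$. The truncated variables have variance at most $a_r^2/r$, so Kolmogorov's maximal inequality gives (i).

Esseen's inequality~\cite{Esseen} states that a sum of independent variables $X_j$ falls into any given interval of length $a$ with probability
$$
\lesssim\Big(\sum_j\E\min\{1,(X_j-X_j')^2/a^2\}\Big)^{-1/2},
$$
where $X_j'$ is an independent copy of $X_j$. Combine this with the symmetrization inequality $\P[|\xi-\mu|>s]\le2\P[|\xi_1-\xi_2|>s]$ to obtain (ii).
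\end{proof}

The following result is Lemma~4 of~\cite{Soze2}.

\begin{lemma}\label{lem:soze}
There are absolute constants $C,c>0$ with the following property. Let $m\ge2$, let $w_1,\ldots,w_m$ be real numbers with $\sum w_i=0$ and $\sum w_i^2=1$, and let $\pi$ be a uniform random permutation of $\{1,\ldots,m\}$. Then $Z=\sum_iw_i\pi(i)$ satisfies
$$
\P[|Z-x|\le1]\le\frac Cm\,e^{-c|x|/m},\qquad x\in\R.
$$
\end{lemma}

The last lemma uses the notation of Section~\ref{sec:walks}.

\begin{lemma}\label{lem:hoeffding}
For every fixed set $\mathcal K\subset\{1,\ldots,k\}$,
$$
\E\Big[\Big(\sum_{j\in\mathcal K}(\xi_j-\bar\xi)\Big)^4\,\Big|\,\cA_k\Big]\le4\sigma^4.
$$
\end{lemma}
\begin{proof}
Given $\cA_k$, the summands are a sample without replacement. By Hoeffding's theorem~\cite[Theorem~4]{Hoeffding}, the expectation of a convex function of their sum does not decrease if we sample with replacement instead. For that sample the fourth moment is at most $3\sigma^4+\sum_j(\xi_j-\bar\xi)^4\le4\sigma^4$.
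\end{proof}

\end{document}
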